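\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bx}{\mathbf x}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Pin}{\mathrm{Pin}}

\title{Interfaces in supercritical Voronoi percolation\\ have polylogarithmic width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
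\maketitle

\begin{abstract}
Condition Voronoi percolation in dimension $d\geq3$, at any $p\in(p_c,1)$, on the event that a laterally periodic box of side $L$ has no open crossing from bottom to top. We prove that, with high probability, the disconnection takes place inside a horizontal slab of thickness $(\log L)^C$, and inside no slab of thickness $c\log L$. This is the upper bound predicted by capillary wave theory, up to the power of the logarithm, in the whole supercritical phase. The proof constructs a stress tensor for the Voronoi tessellation, identifies its large-scale value with the surface tension, and deduces that the interface is approximately harmonic.
\end{abstract}

\section{Introduction}\label{sec:intro}

\textbf{Motivation.} Supercritical sharpness says that disconnecting a large region above the critical point requires a closed surface, whose cost is proportional to its area. It was proved for Bernoulli percolation on $\Z^d$ by Grimmett \& Marstrand \cite{GM} (see \cite{DERST} for general transitive graphs), and for Voronoi percolation by Dembin \& Severo \cite{DS}. The latter list surface-order large deviations and the Wulff construction among the questions that their theorem makes accessible. Behind these questions lies the problem of describing the closed surface itself.

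On the lattice, the macroscopic answer is due to Cerf \cite{Cer} and Bodineau \cite{Bod}: the surface minimises an area functional weighted by the surface tension. See \cite{CMN} for related results on strongly correlated models. Such theorems locate a surface of size $L$ up to an error $o(L)$. Capillary wave theory \cite{BLS} predicts much more. The height of the surface should behave like a massless field in $d-1$ dimensions, so that its fluctuations are at most logarithmic once $d\geq3$.

The classical theorems at this precision concern interfaces that are held rigid by a lattice. They require low temperature \cite{Dob,GG,GL} or correlation inequalities for the Ising model \cite{vB}. Non-perturbative fluctuation theory is available for one-dimensional objects, such as planar interfaces \cite{CIV}, whose width is of order $\sqrt L$, and long finite connections \cite{AK,FH}. In an isotropic model there is no lattice to hold the interface, and no flat ground state to expand around, even when $p$ is close to $1$. We know of no earlier polylogarithmic bound for a percolation interface that holds in the whole supercritical phase.\\

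\textbf{Main results.} Consider the cylinder $\cC=(\R/L\Z)^{d-1}\times\R$, and call its last coordinate $z$ the height. Take a Poisson process of intensity $1$ on $\cC$, whose points we call \emph{nuclei}. Colour them independently, black with probability $p$ and white otherwise. Let $V$ be the union of the closed Voronoi cells of the black nuclei, and let $p_c$ be the percolation threshold of the same model in $\R^d$. For $a<b$, let $D(a,b)$ be the event that no path in $V$ joins $\{z\leq a\}$ to $\{z\geq b\}$. On $D(0,L)$, define the \emph{width of the interface} by
\[
\mathsf W\coloneqq\inf\{b-a:\ 0\leq a<b\leq L,\ D(a,b)\text{ occurs}\}.
\]

\begin{theorem}[Polylogarithmic width]\label{thm:width}
For every $d\geq3$ and $p\in(p_c,1)$ there are $c,C\in(0,\infty)$ such that
\[
\P\big[\,c\log L\leq \mathsf W\leq(\log L)^C\ \big|\ D(0,L)\big]\to1\qquad\text{as }L\to\infty.
\]
\end{theorem}

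The proof also gives the cost of the interface up to a nearly boundary-order error.

\begin{theorem}[Surface tension]\label{thm:tension}
For every $d\geq3$ and $p\in(p_c,1)$ there are $\sigma,C\in(0,\infty)$ such that, for $L$ large,
\[
\big|\log\P[D(0,L)]+\sigma L^{d-1}\big|\leq L^{d-2}(\log L)^C.
\]
\end{theorem}

\begin{remark}
The content of Theorem~\ref{thm:width} is the upper bound. The lower bound comes from local spikes, and shows that only the exponent $C$ can be improved. We do not determine this exponent or the variance of the height at a given point. Nor do we treat droplets of prescribed volume.\\
\end{remark}

\textbf{Strategy of proof.} We first represent the interface by a connected set of bad blocks, the \emph{wall}. Cutting and pasting in the manner of \cite{Cer,Bod} shows that, at every scale $r$ above a power of $\log L$, the wall is within $o(r)$ of a plane. Such arguments lose a boundary term $r^{d-2}$, whereas a bump of height $A$ costs only $A^2r^{d-3}$. They therefore cannot see heights below $\sqrt r$.

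To go further we bend the configuration instead of cutting it. A volume-preserving deformation preserves the Poisson process, and it changes the tessellation only where $d+2$ nuclei become cospherical. Benjamini \& Schramm \cite{BS} counted such defects to study conformal changes of metric. For a general deformation they are too numerous to ignore. We remove most of them by moving the nuclei involved, in the spirit of Richthammer's treatment of hard constraints \cite{Ric}. To first order, the logarithm of the Jacobian of this correction is linear in the strain. Its coefficient, summed along the wall, is our \emph{stress tensor}.

The stress satisfies two estimates. It is approximately conserved, because deformations cannot create probability. Its average over a flat piece of the wall is determined by the surface tension, because a linear stretch changes the area by a known amount. These are percolation counterparts of the sum rule of \cite{TZ} and of the Kirkwood--Buff formula \cite{KB}. Together they give an approximate mean value property for the height, with only a polylogarithmic additive error. We conclude by a large-scale regularity argument, an idea familiar from homogenization \cite{AS}.\\

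\textbf{Organization of the paper.} Section~\ref{sec:wall} defines the wall and the surface tension. Section~\ref{sec:flat} proves that the wall is flat. Section~\ref{sec:main} states the mean value property and deduces both theorems from it. Section~\ref{sec:stress} constructs the stress and proves that property.\\

\textbf{Notation.} We write $B_r(x)$ for Euclidean balls and $\Lambda_r(x)=x+[-r,r]^d$. A \emph{black path} is a path in $V$, and ``$A\nlr A'$ in $Q$'' means that no black path in $Q$ joins $A$ to $A'$. An \emph{empty ball} is an open ball containing no nucleus. Subsets of $\cC$ are identified with periodic subsets of $\R^d$ when convenient. The constants $c,C>0$ depend only on $d$ and $p$, and $L$ is always large.

\section{The wall and the surface tension}\label{sec:wall}

We rescale space by $1/\ell$, where $\ell\in[\ell_0,2\ell_0]$ is chosen so that the new value of $L$ is an integer. The intensity becomes $\lambda=\ell^d$. The constant $\ell_0$ is fixed below, and all estimates are uniform in $\ell$.

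Integer points are called \emph{sites}, and $\square_x\coloneqq\Lambda_{1/2}(x)$. Two sites are $*$-adjacent if their $\ell^\infty$ distance is $1$. For a set $N$ of sites, $N^k$ is the union of the cubes $\square_x$ over the sites $x$ within $\ell^\infty$ distance $k$ of $N$. A site $x$ is \emph{good} if the following two conditions hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(G1)] Every point of $\Lambda_{50}(x)$ is within distance $1/10$ of a nucleus.
\item[(G2)] A black path joins $\square_x$ to $\partial\Lambda_6(x)$, and only one component of $V\cap\Lambda_8(x)$ meets both $\Lambda_2(x)$ and $\partial\Lambda_4(x)$.
\end{itemize}
We call this component the \emph{main cluster} of $x$. It meets every black path that visits $\square_x$ and leaves $\Lambda_4(x)$. In particular, the main clusters of $*$-adjacent good sites intersect.

The local uniqueness theorem \cite[Theorem 1.2]{DS} states that, for $p>p_c$, the probability that two components of $V\cap\Lambda_{2n}$ meet both $\Lambda_{n/2}$ and $\partial\Lambda_n$ tends to $0$ as $n\to\infty$. Since $V$ percolates, $\P[x\text{ is good}]\to1$ as $\ell\to\infty$. Goodness depends only on the nuclei in $\Lambda_{51}(x)$. Given a set $W$ of $m$ sites, there are at most $2^{m+3^dn}$ sets of $n$ sites all of whose $*$-components meet $W$. We can therefore fix $\ell_0$ so that
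\begin{equation}\label{eq:peierls}
\P[\text{one of these sets consists of bad sites}]\leq 2^me^{-n}.
\end{equation}

\subsection{Basic tools}

Set $H\coloneqq L^d$ and $L_*\coloneqq L/(100d)$, and let $w$ be the least power of $2$ above $(\log L)^7$. Write
\[
D\coloneqq D(-H,H),\qquad Z\coloneqq\P[D].
\]
An event is \emph{negligible} if, for every $k$, its probability is at most $L^{-k}Z$ for $L$ large. We will often take a union of $L^C$ events of probability at most $e^{-(\log L)^2}Z$. Such a union is negligible.

Events preserved by adding white nuclei and removing black ones are called \emph{decreasing}. They are positively correlated by the FKG inequality \cite[Theorem 20.4]{LP}. In particular, a set covered by $m$ unit cubes is disjoint from $V$ with probability at least $e^{-Cm}$. We refer to imposing this event as \emph{whitening} the set. Whitening $\{z=0\}$ gives $Z\geq e^{-CL^{d-1}}$.

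A \emph{disconnection event in $Q$} is an event that depends only on $V\cap Q$ and is preserved when this set is made smaller.

\begin{lemma}[Decoupling]\label{lem:dec}
Let $E_1,\dots,E_k$ be disconnection events in sets $Q_i\subset\{|z|\leq3H\}$ at mutual distance more than $2w$. Let $F$ depend on the nuclei at distance more than $w$ from all the $Q_i$. Then
\[
\P[F\cap E_1\cap\dots\cap E_k]\leq2^k\,\P[F]\prod_i\P[E_i].
\]
If $Q_i$ has $\ell^\infty$ diameter at most $L/2$, the probabilities of $E_i$ in $\cC$ and in $\R^d$ agree up to a factor $2$.
\end{lemma}
\begin{proof}
As in \cite{DS}, we truncate. Let $E_i^w\supset E_i$ be the event obtained by replacing $V$ with the set of points of $V$ within distance $w$ of a black nucleus. It is decreasing and depends only on the nuclei within distance $w$ of $Q_i$. The event that every point of $Q_i$ is within distance $w$ of a white nucleus is also decreasing. It has probability at least $1/2$, and on it $E_i^w$ and $E_i$ coincide. Hence $\P[E_i^w]\leq2\P[E_i]$, and both claims follow.
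\end{proof}

Call $(y,\rho)$ \emph{typical} if $\Lambda_{10\rho}(y)$ contains at most $2\lambda(20\rho)^d$ nuclei and no empty ball of radius $\rho/10$. This fails with probability at most $Ce^{-c\rho^d}$. The event that no black path crosses $\{|z|\leq H\}$ outside $\Lambda_{12w}(y)$ has probability at most $e^{Cw^{d-1}}Z$, as one sees by whitening $\partial\Lambda_{12w}(y)$. By Lemma~\ref{lem:dec},
\begin{equation}\label{eq:typical}
D\cap\{(y,w)\text{ is not typical for some site $y$ with }|z|\leq2H\}\quad\text{is negligible.}
\end{equation}

We also need an operation on configurations. Let $Q$ be a box with integer corners and sides at least $10$, and let $Q'$ be obtained by moving its faces inwards by $3$. Divide $Q$ into \emph{small cubes} of side $1/(10d)$. To \emph{seal} $Q$ is to do the following: delete the black nuclei of $Q\setminus Q'$; add a uniformly placed white nucleus to each small cube of $Q\setminus Q'$ that has none; and resample the configuration in $Q'$.

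\begin{lemma}[Sealing]\label{lem:seal}
After sealing, the surface midway between $\partial Q$ and $\partial Q'$ is white. Outside this surface, the new black set is contained in the old one. If $F$ depends only on the nuclei in $Q'$, the image of the measure $1_F\P$ under sealing is at most $e^{C|\partial Q|}\,\P[F]\,\P$.
\end{lemma}
\begin{proof}
Every point of the middle surface is within $1/10$ of a white nucleus, and at distance at least $3/2$ from $Q'$ and from $\partial Q$. So this surface is white, and a point outside it is closer to one of these white nuclei than to $Q'$. This gives the first two claims. In each small cube of $Q\setminus Q'$, the new law has bounded density with respect to $\P$, which gives the third.
\end{proof}

\subsection{The wall}

A \emph{wall} is a triple $(N,\Omega_0,\Omega_1)$ with the following properties. The set $N$ is a finite $*$-connected set of sites containing $0$. The cubes outside $N^{10}$ are partitioned into two families, whose unions $\Omega_0$ and $\Omega_1$ are disjoint closed sets. Finally, $\Omega_1$ contains all high enough points, and $\Omega_0$ all low enough points.

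Let $\cN$ be the $*$-cluster of bad sites containing $0$. For a large constant $C_0$, let $\cI$ be the event that
\begin{itemize}
\item there is a wall $(\cN,\Omega_0,\Omega_1)$ with $\Omega_0\nlr\Omega_1$;
\item $|\cN|\leq C_0L^{d-1}$, and every point of $\cN^{20}$ is within distance $w/10$ of a nucleus.
\end{itemize}
If several walls qualify, we select the first in a fixed order. We write $\Sigma\coloneqq\cN^{10}$. Note that $\cI\subset D$, and that $\Sigma$ meets every vertical line.

The sites $*$-adjacent to $\cN$ satisfy (G1). Hence
\begin{equation}\label{eq:layer}
\text{every point of }\cN^{20}\setminus\mathrm{int}\,\cN^0\text{ is within distance $1/10$ of a nucleus.}
\end{equation}
Consequently, an empty ball of radius more than $1/2$ that touches $\cN^{19}$ lies in $\cN^1$. A black path from $\Omega_0$ to $\Omega_1$ contains such a path inside $\cN^{10}$. We obtain the following locality property.
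\begin{itemize}
\item[(L)] The event that $\cI$ occurs with a given wall $(N,\Omega_0,\Omega_1)$ depends only on the positions of the nuclei in $N^{52}$ and the colours of those in $N^{12}$.
\end{itemize}

\begin{lemma}\label{lem:wall}
For $-H\leq a<b\leq H$, the event $D(a,b)$ is contained in the union of a negligible event and of the translates of $\cI$ by sites of height in $[a-2,b+2]$. Moreover, $Z\leq L^Ce^{-L^{d-1}}$.
\end{lemma}
\begin{proof}
We use a parity argument as in \cite{Tim}. Assume $D(a,b)$. For a good site $x$, set $\chi(x)=1$ if its main cluster is connected to $\{z\geq b\}$, and $\chi(x)=0$ otherwise. For bad sites set $\chi=1_{z\geq b}$. Finitely many nearest-neighbour edges join different values of $\chi$. They lie at heights in $[a-2,b+2]$, and each has a bad endpoint.

Group these edges according to the bad $*$-cluster $N$ that they touch. Each group meets every unit square in an even number of edges. Any lattice loop can be translated vertically away from the group by adding unit squares, so the group meets every loop evenly. It is therefore the edge boundary of a function $\chi_N$ with values in $\{0,1\}$ that vanishes far below. These functions add up to $\chi$ modulo $2$, so one of them equals $1$ far above. Fix the corresponding $N$.

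The sites of $N^1$ that are not in $N$ are good, so $\chi+\chi_N$ is constant modulo $2$ on the sites of $N^1$. It follows that $\chi_N$ agrees on any two $*$-adjacent sites outside $N$. Let $\Omega_i$ be the union of the cubes outside $N^{10}$ on which $\chi_N=i$. A black path from $\Omega_0$ to $\Omega_1$ must visit a cube of $N$. The sites just before its first visit and just after its last one are good, and have different values of $\chi_N$, hence of $\chi$. The path meets both of their main clusters, which is a contradiction. Thus $\Omega_0\nlr\Omega_1$.

The remaining conditions in $\cI$ fail only on a negligible event, by \eqref{eq:peierls}, \eqref{eq:typical} and $Z\geq e^{-CL^{d-1}}$. Finally, $N$ meets every vertical line of sites, so $|N|\geq L^{d-1}$, and \eqref{eq:peierls} gives the bound on $Z$.
\end{proof}

\subsection{Surface tension}

A \emph{prism} $Q$ is an invertible affine image of $[-1,1]^d$. Its \emph{base} is the image of the section $\{x_d=0\}$, and $\mathrm{ar}(Q)$ is the area of the base. The base divides $\partial Q$ into two closed halves. Let $\Pin(Q)$ be the event that these halves are not joined by a black path in $Q$. For a cube of side $\rho$ in $\R^d$, set
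\[
\sigma_\rho\coloneqq-\rho^{1-d}\log\P[\Pin(Q)].
\]
By isotropy, this does not depend on the position or orientation of the cube.

To prove a disconnection we will exhibit a locally constant labelling of $V$ by $0$ and $1$. On $\Pin(Q)$, the labelling that is $1$ on one half of $\partial Q$ and $0$ on the other extends to $V\cap Q$.

\begin{lemma}\label{lem:sigma}
The limit $\sigma\coloneqq\lim_{\rho\to\infty}\sigma_\rho$ exists in $(0,\infty)$. Every prism in $\R^d$ satisfies $\P[\Pin(Q)]\leq e^{-\sigma\,\mathrm{ar}(Q)}$. Moreover,
\begin{equation}\label{eq:Zlower}
Z\geq c\exp(-\sigma_{L/3}L^{d-1}).
\end{equation}
\end{lemma}
\begin{proof}
Tile the base of a large cube by translates of the base of $Q$, up to a remainder along its boundary. Impose $\Pin$ in each translate of $Q$ and whiten the remainder. By FKG, $\limsup\sigma_\rho\leq-\log\P[\Pin(Q)]/\mathrm{ar}(Q)$. Taking $Q$ to be a cube shows that the limit exists, and the bound for prisms follows. Tiling $\{z=0\}$ with the bases of $3^{d-1}$ cubes gives \eqref{eq:Zlower}. Together with Lemma~\ref{lem:wall}, this gives $\sigma>0$.
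\end{proof}

Let $Q$ be a cube of side $\rho$, or its image under a linear map close to the identity. Let $E(Q,a)$ be the event that the two parts of $Q$ at distance more than $a\geq1$ from the plane of its base are disconnected in $Q$. Whitening the remaining band of $\partial Q$ gives
\begin{equation}\label{eq:band}
\P[E(Q,a)]\leq e^{Ca\rho^{d-2}}\,\P[\Pin(Q)].
\end{equation}

\section{The wall is flat}\label{sec:flat}

From now on, statements about the wall are understood to hold on $\cI$. For $x\in\Sigma$, say that a half-space is \emph{$a$-close in $B_r(x)$} if the points of this ball at distance more than $a$ from its boundary belong to $\Omega_1$ on one side and to $\Omega_0$ on the other. We orient it towards $\Omega_1$. Let $\beta(x,r)$ be the infimum of the $a$ for which such a half-space exists. The goal of this section is the following.

\begin{proposition}[Flatness]\label{prop:flat}
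There is $\delta_L\to0$ such that, outside a negligible event, $\beta(x,r)\leq\delta_Lr$ for all $x\in\Sigma$ and $r\geq w^3$. Moreover, $\Sigma$ lies in a horizontal slab of thickness $\delta_LL$.
\end{proposition}

We begin with bounds on area and density.

\begin{lemma}\label{lem:area}
Outside a negligible event, the following hold.
\begin{itemize}
\item[(i)] $|\cN\cap\Lambda_r(x)|\leq Cr^{d-1}$ for all $x$ and all $w\leq r\leq L$.
\item[(ii)] $|\Omega_i\cap\Lambda_r(x)|\geq cr^d$ for $i=0,1$, all $x\in\cN$ and all $w^2\leq r\leq L_*$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a site $x$ with $|z|\leq H/2$, an integer $t\in[3w,L/10]$ and a label $i$, say $i=0$. Let $W$ be the set of sites at $\ell^\infty$ distance $t$ or $t-2w$ from $x$ whose cubes are not in $\Omega_i$. Put $m=|W|$ and $n=|\cN\cap\Lambda_{t-2w}(x)|$. Every $*$-component of $\cN\cap\Lambda_{t-2w}(x)$ meets $W$.

For a given $W$, the following event occurs: outside the interior of $\Lambda_t(x)$, the set $\{z\geq H\}$ is not connected to $\{z\leq-H\}\cup(\partial\Lambda_t(x)\setminus W^0)$. Whitening $W^0$ shows that this event has probability at most $e^{Cm}Z$. By Lemma~\ref{lem:dec} and \eqref{eq:peierls}, given values of $W$ and $n$ thus have probability at most $2e^{Cm-n}Z$. Summing over $W$, we find that outside a negligible event, for all $x,t,i$,
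\begin{equation}\label{eq:nm}
n\leq Cm\log(Ct^{d-1}/m)+(\log L)^2.
\end{equation}
Since $m\leq Ct^{d-1}$ and $|\cN|\leq C_0L^{d-1}$, this proves (i).

Let $x\in\cN$ and $\nu(r)\coloneqq r^{-d}|\Lambda_r(x)\setminus\Omega_i|$. As $\cN$ is connected, $\nu(r)\geq r^{1-d}$. Suppose that $r\geq10w$ and that $\nu(2r)$ is small. Some $t\in[r+3w,2r-1]$ has $m\leq C\nu(2r)r^{d-1}$. The boundary of $\Omega_i$ inside $\Lambda_r(x)$ has area at most $Cn$, so the relative isoperimetric inequality gives $\nu(r)r^d\leq Cn^{d/(d-1)}$. The left side is at least $10w$, so the term $(\log L)^2$ in \eqref{eq:nm} can be absorbed. We get
\[
\nu(r)\leq C\big(\nu(2r)\log(1/\nu(2r))\big)^{d/(d-1)}\leq\nu(2r)^{1+1/d}
\]
whenever $\nu(2r)\leq\nu_0$, for a small constant $\nu_0$. If $\nu(r)\leq\nu_0$ for some $r\geq w^2$, repeated halving gives $\nu(r')\leq\exp(-w^c)$ for some $r'\in[10w,20w]$. This is impossible. Since $\Sigma\cap\Lambda_r(x)$ has volume $O(r^{d-1})$, (ii) follows.
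\end{proof}

The next lemma is a local version of the covering argument of \cite{Cer,Bod}. We refer to \cite{Mag} for sets of finite perimeter.

\begin{lemma}\label{lem:min}
There is $\delta_L\to0$ such that the following holds outside a negligible event. For all sites $x$ with $|z|\leq H/2$ and all integers $r\in[w^3,L_*]$, the set $(\Omega_1-x)/r$ is within distance $\delta_L$, in $L^1(B_1)$, of a set that minimises perimeter in $B_1$.
\end{lemma}
\begin{proof}
Work on the event of Lemma~\ref{lem:area}(i). The rescaled sets then lie in a fixed $L^1$-compact family of sets of bounded perimeter. Let $F$ be a member of this family that is not minimising. We show that $(\Omega_1-x)/r$ lies in a small enough neighbourhood of $F$ with probability at most $e^{-c_Fr^{d-1}}Z$. A finite cover and a diagonal choice of $\delta_L$ then give the lemma. We centre coordinates at $x$.

Take $F'$, $t_1<1$ and $\gamma>0$ with $F\triangle F'\Subset B_{t_1}$ and $\Per(F';B_{t_1})\leq\Per(F;B_{t_1})-\gamma$. Let $\eta\ll\gamma$. Adjusting $t_1$, we can choose $t_2\in(t_1,1)$ such that $F'$ has perimeter less than $\eta$ in the closed annulus between these radii. Let $\delta\ll\eta$. A unit cube is \emph{wrong} for a set $G$ if it is contained neither in $\Omega_1\cap G$ nor in $\Omega_0\setminus G$.\\

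\textbf{Step 1:} \textit{The cost of $F$.} By De Giorgi's structure theorem and the Vitali covering theorem, there are finitely many disjoint closed cubes $Q_j\subset B_{t_1}$, with sides $\rho_j$, such that $\sum_j\rho_j^{d-1}\geq\Per(F;B_{t_1})-\eta$ and $F\cap Q_j$ differs from a half-cube by volume at most $\delta\rho_j^d$. If the neighbourhood of $F$ is small enough, at most $3\delta(r\rho_j)^d$ unit cubes meeting $rQ_j$ are wrong for the corresponding half-space. Let $E_j$ be the event that some pair of sets $\Omega_0,\Omega_1$ with this property is disconnected in $rQ_j$.

On $E_j$, one of the concentric cubes with integer side in $[(1-\sqrt\delta)r\rho_j,r\rho_j]$ has a boundary that meets at most $C\sqrt\delta(r\rho_j)^{d-1}$ wrong cubes. Whitening these produces the event $\Pin$. Sum over the side and over the set of wrong cubes, and use FKG and Lemma~\ref{lem:sigma}. For $\delta$ small, this gives
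\[
\P[E_j]\leq\exp\big(-(\sigma-\eta)(r\rho_j)^{d-1}\big).
\]

\textbf{Step 2:} \textit{The competitor.} Choose a polyhedral set $F''$ within $L^1$ distance $\delta(t_2-t_1)$ of $F'$ in $B_{t_2}$. We require its perimeter to be at most $\Per(F';B_{t_1})+\eta$ in $B_{t_1}$, and at most $2\eta$ in the closed annulus. Shrink the neighbourhood of $F$ if necessary. Then, for some integer $t\in[rt_1+3w,rt_2]$, the set $W$ of cubes that meet $\partial B_t$ and are wrong for $rF''$ has at most $C\delta r^{d-1}$ elements. The following event occurs:
\[
O_{t,W}\coloneqq\Big\{\{z\geq H\}\cup\big((\partial B_t\setminus W)\cap rF''\big)\ \nlr\ \{z\leq-H\}\cup\big((\partial B_t\setminus W)\setminus rF''\big)\text{ outside }B_t\Big\}.
\]

Cover $\partial F''\cap B_{t_1}$, up to area $\eta$, by the bases of finitely many disjoint cubes in $B_{t_1}$ that meet $\partial F''$ only in their bases. Impose $\Pin$ in their dilates by $r$. Whiten $W$ and the rest of $r\partial F''\cap\overline B_t$. Together with $O_{t,W}$, this implies $D$. By FKG,
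\[
\P[O_{t,W}]\leq Z\exp\big(r^{d-1}(\sigma\Per(F';B_{t_1})+C\eta)\big).
\]
There are at most $e^{\eta r^{d-1}}$ pairs $(t,W)$. Lemma~\ref{lem:dec}, applied to $O_{t,W}$ and the $E_j$, bounds the total probability by $Z\exp(-r^{d-1}(\sigma\gamma-C\eta))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Take configurations outside the negligible events above, with $L\to\infty$, and rescale them by radii $r\in[w^3,L_*]$. Along a subsequence, $\Omega_1$ converges locally in $L^1$ to a set $F$ that minimises perimeter in every unit ball. By Lemma~\ref{lem:area}(ii), $\Sigma$ converges locally in Hausdorff distance to $\partial F$, and the labels converge away from $\partial F$.

First let $r=L_*$. By Lemma~\ref{lem:area}(ii) and isoperimetry, every ball of radius $r$ centred on $\cN$ contains at least $cr^{d-1}$ sites of $\cN$. Hence $\cN\subset\{|z|\leq CL\}$, and $\partial F$ is compact and connected in the limiting cylinder. At its highest point it touches a horizontal plane from one side. By the strong maximum principle for minimising boundaries \cite{Sim87}, it equals that plane. This proves the second assertion, and the first for $r\geq L_*$.

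We now use De Giorgi's improvement of flatness (see \cite{Sav}). There are $\theta,\delta_0\in(0,1/4)$ with the following property. If $F$ minimises perimeter in $B_1$, $0\in\partial F$, and $F$ agrees with a half-space at distance more than $\delta\leq\delta_0$ from the boundary of the latter, then the same holds in $B_{2\theta}$ with $\delta\theta/2$ in place of $\delta$. Fix $\delta\leq\delta_0$. By the convergence above, for $L$ large, $\beta(x,r)\leq\delta r$ implies $\beta(x,\theta r)\leq\delta\theta r$, for all $x\in\Sigma$ and $r\in[w^3,L_*]$. Descending from $L_*$, we get $\beta(x,r)\leq\delta r/\theta$ for all $r\geq w^3$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{From a mean value property to the main results}\label{sec:main}

Fix a smooth radial probability density $\psi$ on $\R^{d-1}$ that is positive exactly on the open unit ball. Let $\varphi$ be the compactly supported radial function with $\nabla\varphi(y)=-y\psi(y)$. Writing $g_r\coloneqq r^{1-d}g(\cdot/r)$, we have
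\begin{equation}\label{eq:calderon}
r\,\partial_r\psi_r=(\Delta\varphi)_r.
\end{equation}
The next proposition is the core of the paper. We prove it in Section~\ref{sec:stress}.

\begin{proposition}[Mean value property]\label{prop:mv}
There is $C_*$ such that the following holds outside a negligible event. Let $\ep\in[(\log L)^{-2},1/C_*]$ be a power of $2$, and let $\delta\coloneqq\ep^{C_*}$. Let $(y,z)\in\R^{d-1}\times\R$ be any Euclidean coordinates, and suppose that
\[
(\log L)^{C_*}\leq a\leq\min(A,\delta\rho),\qquad\max(A,\rho)\leq\delta r,\qquad r\leq L_*,\qquad\sup_{\rho'\geq\rho}\sigma_{\rho'}\leq\sigma+\delta.
\]
Let $h:\R^{d-1}\to[-A,A]$ be measurable. Assume that, inside $\{|y|\leq2r,\ |z|\leq2r\}$,
\begin{itemize}
\item $\Omega_1$ contains $\{z>A\}$ and $\Omega_0$ contains $\{z<-A\}$;
\item every $(y',z')\in\Sigma$ satisfies $|z'-h(y)|\leq a$ whenever $|y-y'|\leq2d\rho$.
\end{itemize}
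Then
\[
\Big|\int h\,(\Delta\varphi)_r\Big|\leq C\ep A+a/\delta.
\]
\end{proposition}

We apply it twice, working outside the negligible events of Propositions~\ref{prop:flat} and \ref{prop:mv}. The first application, with $\ep$ fixed, shows that the wall is a graph at large scales. Set $r_1\coloneqq w^3+(\log L)^{C_*}$, and let $\mathsf A$ be the difference between the greatest and the least height in $\Sigma$.

\begin{lemma}\label{lem:holder}
Let $\rho\geq r_1^2$. If the horizontal projections of two points of $\Sigma$ are within distance $\rho$, then their heights differ by at most $Cr_1\sqrt\rho$.
\end{lemma}
\begin{proof}
We use a blow-up argument as in \cite{Sim97}. If two half-spaces are $a$-close in $B_r(x)$, with $x\in\Sigma$ and $a\leq cr$, then their normals differ by at most $Ca/r$. By Proposition~\ref{prop:flat}, this allows us to compare planes at consecutive dyadic scales above $r_1$.

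We claim that, for $L$ large,
\[
M\coloneqq\sup\{\beta(x,r)/\sqrt r:\ x\in\Sigma,\ r\geq r_1\}\leq r_1.
\]
Suppose that this fails along a sequence $L\to\infty$. Choose $(x,r)$ with $A\coloneqq\beta(x,r)\geq M\sqrt r/2$. By Proposition~\ref{prop:flat}, $A/r\to0$. Hence $r\geq r_1^2$ and $A\geq r_1^2/2$. Periodicity of $\Sigma$ gives $A\leq\mathsf A\leq C\beta(x,4dL)\leq CM\sqrt L$, so $r\leq CL$.

Use coordinates $(y,z)$ adapted to an optimal half-space in $B_r(x)$. Fix $\Gamma\geq1$ and $\eta\in(0,1)$, and take $L$ large. Comparing planes along dyadic scales gives two facts. First, $|z|\leq C_\Gamma A$ on $\Sigma\cap B_{\Gamma r}(x)$. Second, at a point of this set, the optimal plane at scale $3\eta r$ has error at most $C\sqrt\eta A$ and slope at most $C_\Gamma\eta^{-1/2}A/r$. It follows that two points of $\Sigma\cap B_{\Gamma r}(x)$ with $|y-y'|\leq\eta r$ satisfy
\begin{equation}\label{eq:equi}
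|z-z'|\leq C_\Gamma\sqrt\eta\,A.
\end{equation}

Divide $y$ by $r$ and $z$ by $A$. Since $\Sigma$ separates $\Omega_0$ from $\Omega_1$, \eqref{eq:equi} shows that a subsequence of the rescaled sets converges locally uniformly to the graph of a continuous function $h_\infty$ on $\R^{d-1}$. By the definition of $M$, on each ball $\{|y|\leq\Gamma\}$ this function is within $C\sqrt\Gamma$ of an affine function. It is not itself affine, since otherwise $\beta(x,r)=o(A)$.

Fix $y_0$, $\ep$ and a small $s>0$, so that $sr\leq L_*$. For $\eta$ small and then $L$ large, we apply Proposition~\ref{prop:mv} centred at $(ry_0,0)$, with radius $sr$, with $\rho=\eta r$, and with $h(y)$ the $z$-coordinate of a point of $\Sigma$ above $y$. By \eqref{eq:equi}, we may take $a=C_\Gamma\sqrt\eta A$, where $\Gamma$ depends only on $y_0$. Dividing by $A$ and passing to the limit gives
\[
|h_\infty*(\Delta\varphi)_s(y_0)|\leq C_\Gamma(\ep+\sqrt\eta/\delta).
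\]
Let $\eta\to0$ and then $\ep\to0$. We find that $h_\infty*\varphi_s$ is harmonic for all small $s$, so $h_\infty$ is harmonic. Its second derivatives at any given point are then $O(\Gamma^{-3/2})$ as $\Gamma\to\infty$. So it is affine, and this contradiction proves the claim.

The normals at scales $r$ and $2r$ thus differ by at most $Cr_1/\sqrt r$, and they tend to the vertical as $r\to\infty$. Summing, we see that the normal at scale $r$ is within $Cr_1/\sqrt r$ of the vertical. Hence points of $\Sigma$ at distance at most $r$ have heights within $Cr_1\sqrt r$, for every $r\geq r_1$. The lemma follows.
\end{proof}

The second application uses $\ep\asymp(\log L)^{-2}$, and so it needs a rate of convergence for $\sigma_\rho$.

\begin{lemma}\label{lem:rate}
For $\rho$ large, $\sigma_\rho\leq\sigma+C\rho^{-1/3}$.
\end{lemma}
\begin{proof}
Let $w\leq a\leq\rho/4$ and $\rho\leq L/3$. Suppose that, outside a negligible event, the heights of $\Sigma$ above any horizontal square of side $\rho$ differ by at most $a$. Choose $k=\lfloor L/(\rho+3w)\rfloor^{d-1}$ such squares at mutual distance at least $3w$. Above each of them, $E(Q,a+1)$ occurs for a cube $Q$ of side $\rho$ centred at an integer height in $[-H,H]$. By Lemma~\ref{lem:wall}, $Z$ is at most $L^C$ times the probability of this. Lemma~\ref{lem:dec}, \eqref{eq:band} and a sum over the heights give
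\begin{equation}\label{eq:columns}
-\log Z\geq k\big(\sigma_\rho\rho^{d-1}-Ca\rho^{d-2}\big).
\end{equation}
Comparing with \eqref{eq:Zlower}, we obtain
\begin{equation}\label{eq:compare}
\sigma_\rho\leq\sigma_{L/3}+C(a/\rho+\rho/L).
\end{equation}
Given $\rho$, take $L=\lceil3\rho^2\rceil$. By Lemma~\ref{lem:holder}, we may take $a=Cr_1\sqrt\rho$. Then $\sigma_\rho\leq\sigma_{L/3}+C\rho^{-1/3}$ with $L/3\geq\rho^2$. Iterating proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
\textbf{Step 1:} \textit{The height of the wall.} Use the standard coordinates, and let $h(y)$ be the greatest height of $\Sigma$ above $y$. Take $\ep\asymp(\log L)^{-2}$, let $\rho$ be a large power of $\log L$, and set $a=Cr_1\sqrt\rho$. Let $r_2$ be a still larger power of $\log L$.

By Lemmas~\ref{lem:holder} and \ref{lem:rate}, Proposition~\ref{prop:mv} applies around every point $(y,h(y))$, for all $r\in[r_2,L_*]$, with $A=\max(a,\min(\mathsf A,Cr_1\sqrt r))$. Here we truncate $h$ at distance more than $3r$ from $y$, which does not affect the integral. By \eqref{eq:calderon},
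\[
\|r\,\partial_r(h*\psi_r)\|_\infty\leq C\ep\mathsf A+(\log L)^C\qquad\text{for }r\in[r_2,L_*].
\]
Lemma~\ref{lem:holder} also gives $\|h-h*\psi_{r_2}\|_\infty\leq(\log L)^C$. Integrating in $r$,
\[
\|h-h*\psi_{L_*}\|_\infty\leq C\mathsf A/\log L+(\log L)^C.
\]
A fixed convolution power of $\psi_{L_*}$ has density at least $cL^{1-d}$ on the torus, so convolving with it contracts oscillations by a factor $1-c$. Therefore $\operatorname{osc}h\leq C\|h-h*\psi_{L_*}\|_\infty$. As $\mathsf A\leq\operatorname{osc}h+a$, we conclude that $\mathsf A\leq(\log L)^C$.

Thus there is an integer $m\in[w,(\log L)^C]$ such that, outside a negligible event, $\cI$ implies $\Sigma\subset\{|z|<m\}$, and hence $D(-m,m)$.\\

\textbf{Step 2:} \textit{The upper bound.} By Lemma~\ref{lem:wall} and Step 1,
\begin{equation}\label{eq:ZD}
\P[D(0,L)]\leq Z\leq L^C\,\P[D(-m,m)]\leq L^C\,\P[D(0,L)].
\end{equation}
Negligible events therefore have vanishing conditional probability given $D(0,L)$. By Lemma~\ref{lem:wall} again, with conditional probability tending to $1$, $D(j-m,j+m)$ occurs for some $j\in[-2,L+2]$.

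It remains to exclude $j\notin[m,L-m]$. That case has probability at most $2q$, where $q\coloneqq\P[D(-2m,2m)]\leq Z$. The slab $\{0\leq z\leq L\}$ contains $k=\lfloor L/(7m)\rfloor$ slabs of thickness $4m$ at mutual distance at least $3m$. By Lemma~\ref{lem:dec} and inclusion--exclusion, $\P[D(0,L)]\geq kq-4k^2q^2\geq kq/2$. So the excluded case has conditional probability at most $4/k$. Hence $\mathsf W\leq2m$ with conditional probability tending to $1$.\\

\textbf{Step 3:} \textit{The lower bound.} Let $k=\lfloor c\log L\rfloor$. Take $c'L^{d-1}$ disjoint horizontal translates $Q_j$ of $[-6,6]^{d-1}\times[-6,k+6]$. Starting from a configuration in $D(0,k)$, seal $Q_j$. Condition the new sample in $Q_j'$ to have no white nucleus, and a black nucleus in every small cube.

By Lemma~\ref{lem:seal}, the slab $\{0\leq z\leq k\}$ is now crossed, but only by paths inside $Q_j$. These events are disjoint for different $j$, and they are contained in $D(-7,k+7)$. The operation maps $\P$ to a measure at most $e^{Ck}\P$. Hence
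\[
\P[D(0,k)]\leq Ce^{Ck}L^{1-d}\,\P[D(0,L)].
\]
A union bound over integer heights gives $\P[\mathsf W<k-1\mid D(0,L)]\leq Ce^{Ck}L^{2-d}$, which tends to $0$ if $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tension}]
By Step 1 above, \eqref{eq:columns} and \eqref{eq:compare} hold with $a=2m$. Iterating \eqref{eq:compare} as before gives $0\leq\sigma_\rho-\sigma\leq(\log\rho)^C/\rho$. Combine this with \eqref{eq:Zlower}, with \eqref{eq:columns} for $\rho=L/3-3w$, and with \eqref{eq:ZD}. Finally, the product $\sigma L^{d-1}$ is unchanged when the initial rescaling is undone.
\end{proof}

\section{The stress tensor}\label{sec:stress}

It remains to prove Proposition~\ref{prop:mv}. Fix $\ep$ as in its statement. For a large constant $C_1$, set
\[
K\coloneqq\ep^{-3},\qquad\vartheta\coloneqq\ep^{C_1},\qquad R\coloneqq\text{the least power of $2$ above }C_1(\log1/\ep)^{1/d}.
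\]
Note that $K=o(w)$. The constants $C_1,C_2,C_3,C_*$ are chosen in this order. Unnumbered constants may depend on $C_1$, but not on the later ones or on $\ep$.

\subsection{Compensating a strain}

For a tuple $\bx=(x_0,\dots,x_{d+1})$ of points of $\R^d$, let $\Theta(\bx)$ be the determinant of the matrix with rows $(1,x_i,|x_i|^2)$. It vanishes on cospherical tuples, is homogeneous, and is invariant under translations and rotations. It is also irreducible. Indeed, as a polynomial in $x_0$, it is generically the equation of a sphere, and its leading coefficient $\pm\det(1,x_i)_{i\geq1}$ is irreducible and does not divide $\Theta$. Call a tuple \emph{$\kappa$-critical} if it is within distance $\kappa$ of $\{\Theta=0\}$.

\begin{lemma}\label{lem:vol}
Among tuples of points in $\Lambda_\rho$, with $\rho\geq2$, the following hold.
\begin{itemize}
\item[(i)] The $\kappa$-critical tuples have volume at most $\rho^C\kappa$.
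\item[(ii)] If $\kappa\leq\vartheta$, the $\kappa$-critical tuples with $|\nabla\Theta|\leq2\vartheta$ have volume at most $\rho^C\kappa\vartheta^c$. The same bound holds for pairs of distinct overlapping tuples, of which the first is $\kappa$-critical and the second has $|\Theta|\leq2\vartheta$.
\item[(iii)] The tuples with $|\Theta|\leq\kappa$ and $|\nabla\Theta|\geq\vartheta$ have volume at most $\rho^C\kappa/\vartheta$.
\end{itemize}
\end{lemma}
\begin{proof}
By homogeneity it suffices to work in a fixed ball. We use Wongkew's theorem \cite{Won}: inside a ball of radius $t\geq\kappa$ in $\R^n$, the $\kappa$-neighbourhood of a real algebraic set of codimension $k$ has volume at most $C\kappa^kt^{n-k}$, where $C$ depends only on $n$ and the degree. This gives (i).

In (ii), the second condition bounds a polynomial $\Theta'$, which is either $|\nabla\Theta|^2$ or the determinant of the other tuple. By irreducibility, $\{\Theta=\Theta'=0\}$ has codimension at least $2$. By the \L ojasiewicz inequality, our set lies within distance $t=C\vartheta^c$ of it, and so is covered by $Ct^{2-n}$ balls of radius $t$. In each of them, the $\kappa$-critical tuples have volume at most $C\kappa t^{n-1}$.

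For (iii), consider a line in the $j$th coordinate direction. Since $\Theta$ has bounded degree, the subset of this line where $|\Theta|\leq\kappa$ and $|\partial_j\Theta|\geq c\vartheta$ has length at most $C\kappa/\vartheta$.
\end{proof}

For a symmetric matrix $S$, let $\pi_S(\bx)$ be the orthogonal projection of the velocity $(Sx_0,\dots,Sx_{d+1})$ onto $\nabla\Theta(\bx)$. It is translation invariant and has norm at most $C|S|\operatorname{diam}(\bx)$. If we subtract it from that velocity, then $\Theta$ is constant to first order.

A \emph{block} is a cube $B$ of side $K$ with integer corners, and $x_B$ denotes its centre. Choose a smooth symmetric function $g_B(\bx)\in[0,1]$, covariantly in $B$ and with $|\nabla g_B|\leq\ep^{-C}$, such that:
\begin{itemize}
\item $g_B=0$ unless $\bx\subset B$, $d(\bx,\partial B)\geq R$, $\operatorname{diam}(\bx)\leq2R$, $|\Theta|\leq2\vartheta$ and $|\nabla\Theta|\geq\vartheta$;
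\item $g_B=1$ if $\bx\subset B$, $d(\bx,\partial B)\geq2R$, $\operatorname{diam}(\bx)\leq R$, $|\Theta|\leq\vartheta$ and $|\nabla\Theta|\geq2\vartheta$.
\end{itemize}
If $X\in B^n$ lists the nuclei in $B$ and $n\leq2\lambda(20K)^d$, define
\[
u_S(X)\coloneqq-\sum_{\bx\subset X}g_B(\bx)\,\pi_S(\bx),
\]
where each term displaces the $d+2$ nuclei of its tuple. For larger $n$, set $u_S=0$.

The field $u_S$ is linear in $S$ and has $C^1$ norm at most $\ep^{-C}|S|$. It does not move nuclei near $\partial B$. If $|S|$ is below a large power of $\ep$, the map $X\mapsto X+u_S(X)$ is therefore a diffeomorphism of $B^n$ that moves each nucleus by less than $1/100$. For trace-free $S$, its Jacobian $J_B$ satisfies
\begin{equation}\label{eq:jac}
\log J_B=\tau_B\cdot S+O(\ep^{-C}|S|^2),\qquad|\tau_B|\leq\ep^{-C}.
\end{equation}
Here $\tau_B=\tau_B(X)$ is the trace-free symmetric matrix defined by $\tau_B\cdot S=\operatorname{div}u_S$.

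A \emph{grid} is one of the $K^d$ lattice tilings of $\R^d$ by blocks. We define the \emph{stress} of the wall as the matrix-valued measure
\[
T\coloneqq K^{-d}\sum_{B:\ B\cap\cN^{52}\neq\emptyset}\tau_B\,\delta_{x_B}.
\]
This is the average over all grids of the corresponding sum in one grid.

\subsection{Deformations}

For a cube $U$, let $U_j$ be the concentric cube whose faces are moved inwards by $jw$ (outwards if $j<0$). A \emph{deformation} consists of a grid, a cube $U\subset\{|z|<H/2\}$ of any orientation with side in $[w^2,3L_*]$, and a smooth vector field $v$ such that
\[
b\coloneqq\sup\big(|\nabla v|^2+|\nabla^2v|\big)\leq\ep^{C_2}.
\]
We allow two types of field:
\begin{itemize}
\item[(a)] $|v|\leq1$ and $v$ is supported in $U_{20}$, in which case we regard $v$ as a field on $\cC$;
\item[(b)] $v(x)=Sx$ with $S$ symmetric and trace-free, in which case we regard $v$ as a field on $\R^d$.
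\end{itemize}
Let $S(x)$ be the symmetric part of $\nabla v(x)$, and let $\Phi_t$ be the flow of $v$. For both types and all $t\in[0,1]$, the map $\Phi_t$ is $1.01$-bi-Lipschitz, and
\begin{equation}\label{eq:flow}
\Phi_t(x')-\Phi_t(x)=(I+t\nabla v(x))(x'-x)+O\big(b(1+|x'-x|)^2\big).
\end{equation}

The blocks of the grid that are centred in $U$ are called \emph{active}. Let $u$ equal $u_{S(x_B)}$ in each active block $B$, and $0$ elsewhere. We move the nuclei along
\[
X_t\coloneqq\Phi_t\big(X+tu(X)\big),\qquad t\in[0,1].
\]
A nucleus starting in $U_{10}$ is \emph{exposed} if, at some time, it lies on the boundary of an empty ball together with $d+1$ other nuclei. Let $\cJ$ be the number of exposed nuclei starting in $\cN^{12}$.

Let $Y$ be a coloured Poisson process on $\cC$ of intensity $\lambda\det\nabla\Phi_1$. Given a wall $(N,\Omega_0,\Omega_1)$, write $\Omega_i'\coloneqq\Omega_i\setminus\mathrm{int}\,N^{11}$. We say that this wall \emph{survives} in $Y$ if:
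\begin{itemize}
\item for type (a), $\Phi_1(\Omega_0')\nlr\Phi_1(\Omega_1')$ in the tessellation of $\Phi_1(Y)$;
\item for type (b), the same holds inside $\Phi_1(U_{20})$, and moreover $\Omega_0\nlr\Omega_1$ outside $U_{-10}$ in the tessellation of $Y$.
\end{itemize}

\begin{lemma}[Change of measure]\label{lem:change}
Let $\mathbb A$ be a set of walls such that $\operatorname{div}v=0$ within distance $2w$ of each of their sets $N$. Then
\[
\E\Big[1_{\cI}\,1_{(\cN,\Omega_0,\Omega_1)\in\mathbb A}\,(1-p)^{\cJ}\prod_BJ_B\Big]\leq\P[\text{some wall of $\mathbb A$ survives in }Y],
\]
where the product is over the active blocks that meet $\cN^{52}$.
\end{lemma}
\begin{proof}
Define the positions $X$ from those of $Y$ by $Y=X+u(X)$. They determine which nuclei are exposed. We now colour $X$. An unexposed nucleus keeps its colour from $Y$. An exposed nucleus that is white in $Y$ receives an independent colour, black with probability $p$. An exposed nucleus that is black in $Y$ receives no colour.

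Say that $X$ \emph{realises} a wall $(N,\Omega_0,\Omega_1)$ if all nuclei in $N^{12}$ are coloured and the event in (L) occurs. At most one wall is realised. Given the positions, the probability of realising a wall is the conditional probability of the event in (L) for independent colours, multiplied by a factor $1-p$ for each exposed nucleus in $N^{12}$.

On that event, the layer \eqref{eq:layer} confines empty balls throughout the motion. A point of $\Phi_t(N^{11})$ has its nearest nuclei among those starting in $N^{12}$. An empty ball touching one of these lies in $\Phi_t(N^{14})$ and has radius at most $w/5$. The conditional probability above thus depends only on the positions in $N^{52}$ and in the active blocks meeting it. For a wall in $\mathbb A$, the process $Y$ has intensity $\lambda$ on this set, so $X$ has density $\prod_BJ_B$ there with respect to $\P$. Summing over walls, we see that the left side of the lemma is the probability that $X$ realises a wall of $\mathbb A$. It remains to show that a realised wall survives.

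Suppose that a black path for $\Phi_1(Y)$ joins $\Phi_1(\Omega_0')$ to $\Phi_1(\Omega_1')$, inside $\Phi_1(U_{20})$ for type (b). We may assume that it stays in $\Phi_1(N^{11})$. It yields a chain of nuclei from $N^{12}$, black in $Y$, whose consecutive cells meet at time $1$. By \eqref{eq:layer}, the first starts in $\Omega_0$ and the last in $\Omega_1$. As they are coloured in $X$, all of them are unexposed and black in $X$. For type (b) they start in $U_{10}$. For type (a), those starting outside $U_{10}$ have cells that do not move.

Consider an unexposed nucleus of the chain that starts in $U_{10}$. At all times its cell is bounded, and each vertex of the cell has exactly $d+1$ nearest nuclei. Such a vertex persists under small displacements. Hence the set of neighbouring cells is locally constant in $t$, and so constant. The chain therefore also exists at time $0$, which contradicts $\Omega_0\nlr\Omega_1$ in $X$.

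Finally, for type (b), a point of $N^{10}$ outside $U_{-10}$ has the same nearest nuclei in $X$ and $Y$. If it is black for $Y$, it is black for $X$. This gives the second condition for survival.
\end{proof}

\subsection{Few nuclei are exposed}

We first show that rare local events remain rare along the wall.

\begin{lemma}\label{lem:rare}
Let $\rho\in[3,w]$ be an integer, and let $Q_j=\Lambda_{11\rho}(y_j)$ be finitely many disjoint cubes centred at sites. Let $F_j$ depend on the nuclei in $\Lambda_{10\rho}(y_j)$. Then, on $\cI$ and outside an event of probability $e^{-(\log L)^2}Z$,
\[
\sum_{j:\,Q_j\cap\cN^{52}\neq\emptyset}1_{F_j}\leq e^{C\rho^{d-1}}\sum_{j:\,Q_j\cap\cN^{52}\neq\emptyset}\P[F_j]+C(\log L)^2.
\]
\end{lemma}
\begin{proof}
Let $q_j\coloneqq e^{C|\partial Q_j|}\P[F_j]$, with the constant of Lemma~\ref{lem:seal}. If $q_j>1/2$ then $1_{F_j}\leq2q_j$, so we may discard such indices. Put $f_j\coloneqq1-q_j+1_{F_j}$.

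Transport the measure $f_j\P$ on configurations in $Q_j$ by leaving the part $(1-q_j)\P$ unchanged and sealing the part $1_{F_j}\P$. The image is at most $\P$. We can thus couple a sample $Y_j$ of $\P$ with a configuration $X_j$, which may be undefined, so that $X_j$ has the defective law $f_j\P$. When $X_j$ is defined, $Y_j$ is either $X_j$ or a sealed version of it. Do this independently in each cube, and let $X=Y$ have law $\P$ elsewhere.

Let $X'$ equal $X$ where the latter is defined, and $Y$ otherwise. Consider the event that $X'\in\cI$ and that $X_j$ is defined for every $Q_j$ meeting the set $\cN^{52}$ of $X'$. By (L) and a sum over walls, it has probability $\E[1_\cI\prod f_j]$, where the product is over these cubes. On this event $X'\in D$. Since sealing preserves $D$, also $Y\in D$. Thus $\E[1_\cI\prod f_j]\leq Z$. As $\log f_j\geq c1_{F_j}-2q_j$, Markov's inequality concludes the proof.
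\end{proof}

\begin{lemma}\label{lem:exposed}
Fix a deformation, and let $\mathcal K$ be the set of sites within distance $20R$ of a face of its grid. Outside the event \eqref{eq:typical} and an event of probability $L^Ce^{-(\log L)^2}Z$,
\[
\cJ\leq\sum_{x\in\cN\cap2U}\Big(\big(C\ep+\ep^{-1}1_{x\in\mathcal K}\big)|S(x)|+\ep^{-C}b\Big)+(\log L)^C,
\]
where $2U$ is the concentric cube of twice the side.
\end{lemma}
\begin{proof}
For a site $y$, let $\rho(y)$ be the least $\rho\in\{R,2R,4R,\dots,w\}$ such that $(y,\rho')$ is typical for all powers of two $\rho'\in[\rho,w]$. Suppose that $\rho(y)=\rho$ and that $\square_y$ contains an exposed nucleus. There are at most $C\rho^d$ nuclei in $\square_y$. The empty ball responsible for the exposure has radius at most $\rho/5$. So the tuple $\bx$ that becomes cospherical lies initially in $\Lambda_\rho(y)$ and has diameter at most $\rho$.

Each nucleus of $\bx$ occurs in at most $\rho^C$ terms of $u$. By \eqref{eq:flow}, the tuple moves by at most
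\[
\kappa\coloneqq\rho^C\big(|S(y)|+Kb\big)
\]
up to a rigid motion. Hence $\bx$ is $\kappa$-critical.\\

\textbf{Case 1:} $\rho>R$. Then $(y,\rho/2)$ is not typical, and $\Lambda_\rho(y)$ contains a $\kappa$-critical tuple. Call this event $F(y,\rho)$. By the multivariate Mecke formula \cite{LP} and Lemma~\ref{lem:vol}(i),
\[
\P[F(y,\rho)]\leq\rho^Ce^{-c\rho^d}\big(|S(y)|+Kb\big).
\]

\textbf{Case 2:} $\rho=R$. For $C_2$ large, we have $\kappa\leq\vartheta$ and $|\Theta(\bx)|\leq\vartheta$. Consider the following three possibilities:
\begin{itemize}
\item $y$ is within distance $3R$ of a face of the grid;
\item $|\nabla\Theta(\bx)|\leq2\vartheta$;
\item another tuple in $\Lambda_{3R}(y)$ overlaps $\bx$ and has $|\Theta|\leq2\vartheta$.
\end{itemize}
Suppose that none of them holds, and let $B$ be the block containing $y$. It is active. Since $(y,K)$ is typical, $B$ contains at most $2\lambda(20K)^d$ nuclei. Therefore $u$ equals $-\pi_{S(x_B)}(\bx)$ on $\bx$. This cancels the first-order change of $\Theta$ due to $S(x_B)$. The antisymmetric part of $\nabla v(x_B)$ causes no first-order change, by rotation invariance. By \eqref{eq:flow}, $\Theta$ then varies by at most $\ep^{-C}b$ during the motion. Since it vanishes at some time, we arrive at a fourth possibility:
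\begin{itemize}
\item $|\Theta(\bx)|\leq\ep^{-C}b$ and $|\nabla\Theta(\bx)|\geq\vartheta$.
\end{itemize}
Let $F(y,R)$ be the event that some $\kappa$-critical tuple in $\Lambda_R(y)$ satisfies one of these four conditions. By the Mecke formula and Lemma~\ref{lem:vol},
\[
\P[F(y,R)]\leq R^C\big(\vartheta^c+1_{\{y\text{ within $3R$ of a face}\}}\big)|S(y)|+\ep^{-C}b.
\]

We now have $\cJ\leq\sum_\rho\sum_yC\rho^d1_{F(y,\rho)}$, where $y$ ranges over the sites of $\cN^{12}$ whose cubes meet $U_{10}$. Apply Lemma~\ref{lem:rare} for each $\rho$ and each residue class of $y$ modulo $30\rho$. Every $y$ on the right side of that lemma is within $\ell^\infty$ distance $11\rho+53$ of some $x\in\cN\cap2U$, and $|S(y)|\leq|S(x)|+C\rho b$. For $C_1$ large and $\ep$ small,
\[
\sum_{\rho>R}\rho^Ce^{C\rho^{d-1}-c\rho^d}\leq\ep,\qquad\vartheta^c\leq\ep^2,\qquad R^Ce^{CR^{d-1}}\leq\ep^{-1};
\]
the constants in these three inequalities do not depend on $C_1$. The lemma follows.
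\end{proof}

\subsection{Proof of Proposition~\ref{prop:mv}}

Moving the coordinates, $r$ and $\rho$ by $O(1)$ in the region considered changes $a$ and $A$ by $O(1)$, and the integral by $O(A/r)$. We may thus assume that the origin is a site, that the axes come from a fixed $L^{-1}$-net of the orthogonal group, and that $r$ and $\rho$ are integers. All deformations used below then belong to a deterministic family of size $L^C$. We work outside the negligible events that Lemmas~\ref{lem:area} and \ref{lem:exposed} provide for this family.

Fix $U$, $v$ and a set $\mathbb A$ of walls as in Lemma~\ref{lem:change}. Suppose that
\[
\P[\text{some wall of $\mathbb A$ survives}]\leq e^{G}Z
\]
for some real $G$. By Lemma~\ref{lem:change} and Markov's inequality, outside an event of probability $e^{-(\log L)^2}Z$, whenever the wall is in $\mathbb A$ we have
\[
\sum_B\log J_B\leq G+C\cJ+(\log L)^2.
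\]
Insert \eqref{eq:jac} and Lemma~\ref{lem:exposed}, and average over the grids. A given site belongs to $\mathcal K$ for a fraction at most $CR/K\leq\ep^2$ of them. So, outside a negligible event, whenever the wall is in $\mathbb A$,
\begin{equation}\label{eq:master}
\int_US\cdot dT\leq G+\sum_{x\in\cN\cap2U}\big(C\ep|S(x)|+\ep^{-C}b\big)+(\log L)^C.
\end{equation}

\textbf{Step 1:} \textit{The stress of a flat piece.} Let $U$ be a cube of side $\rho$ whose base has unit normal $n$. Let $\mathbb A$ be the set of walls for which, in $2U$, the points at distance more than $C\delta\rho$ from the plane of the base are in $\Omega_1$ above it and in $\Omega_0$ below it. We claim that, when the wall is in $\mathbb A$,
\begin{equation}\label{eq:KB}
\big|T(U)\cdot S-\sigma\rho^{d-1}\,n\cdot Sn\big|\leq C\ep\rho^{d-1}|S|\qquad\text{for all trace-free symmetric }S.
\end{equation}

Use a deformation of type (b) with $|S|=s\coloneqq\ep^{C_3}$. Survival implies two disconnection events for $Y$. The first is $E(\Phi_1(U_{20}),C\delta\rho)$ for the tessellation of $\Phi_1(Y)$. The map $\Phi_1=e^S$ multiplies the area of the base by $|e^{-S}n|=1-n\cdot Sn+O(s^2)$. Also $w\leq\delta\rho$. By \eqref{eq:band} and Lemma~\ref{lem:sigma}, the first event has probability at most
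\[
C\exp\big(-\rho^{d-1}(\sigma-\sigma\,n\cdot Sn-Cs^2-C\delta)\big).
\]

The second event takes place outside $U_{-10}$. Remove from $\partial U_{-10}$ a band of width $C\delta\rho$ around the base. The event says that $\{z\geq H\}$ and the upper remaining part are disconnected from $\{z\leq-H\}$ and the lower remaining part. Imposing $\Pin(U_{-10})$ and whitening the band then gives $D$. By FKG and the hypothesis on $\sigma_{\rho'}$, the second event has probability at most $CZ\exp(\rho^{d-1}(\sigma+C\delta))$.

The truncated versions of these two events, as in the proof of Lemma~\ref{lem:dec}, depend on disjoint parts of $Y$. We may therefore take
\[
G=\rho^{d-1}(\sigma\,n\cdot Sn+Cs^2+C\delta).
\]
By \eqref{eq:master} and Lemma~\ref{lem:area}(i),
\[
T(U)\cdot S\leq\sigma\rho^{d-1}\,n\cdot Sn+C\rho^{d-1}\big(\ep s+\ep^{-C}s^2+\delta\big).
\]
For $C_3$ and then $C_*$ large, the last bracket is at most $3\ep s$. Applying this to $\pm s$ times the elements of an orthonormal basis proves \eqref{eq:KB}.\\

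\textbf{Step 2:} \textit{Bending.} In the coordinates of the proposition, let $f(y)\coloneqq\varphi(y/r)$. Let $\zeta$ be a smooth function equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Consider the field
\[
v(y,z)\coloneqq\zeta(z/r)\,\Big(-z\nabla f(y),\ f(y)+\tfrac12z^2\Delta f(y)\Big).
\]
It satisfies $|v|\leq C$, $|\nabla v|\leq C/r$ and $|\nabla^2v|\leq C/r^2$. Where $|z|\leq r/2$ it is divergence free, and its strain is
\begin{equation}\label{eq:strain}
S(y,z)=z\,\mathsf S(y)+O(z^2/r^3),\qquad\mathsf S\coloneqq\begin{pmatrix}-\nabla^2f&0\\0&\Delta f\end{pmatrix}.
\end{equation}
In particular, $|S|\leq CA/r^2$ on $\cN$.

For a small constant $c$, the fields $\pm cv$ define deformations of type (a) in a cube $U$ of side $3r$. Let $\mathbb A$ be the set of walls with $\operatorname{div}v=0$ within distance $2w$; it contains our wall. The configuration $\Phi_1(Y)$ has law $\P$, and survival implies $\Phi_1(Y)\in D$. So we may take $G=0$. By \eqref{eq:master} and Lemma~\ref{lem:area}(i),
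\begin{equation}\label{eq:ward}
\Big|\int S\cdot dT\Big|\leq r^{d-3}\big(C\ep A+\ep^{-C}\big)+(\log L)^C\leq r^{d-3}\big(C\ep A+a\big).
\end{equation}
The last inequality uses $d\geq3$.\\

\textbf{Step 3:} \textit{Conclusion.} Tile a neighbourhood of $\{|y|\leq r\}$ by squares of side $\rho$ with integer centres $y_j$. Let $U^j$ be the cube of side $\rho$ centred at $(y_j,\lfloor h(y_j)\rfloor)$, taken half-open so that these cubes are disjoint. The support of $T$ lies within distance $w\leq a$ of $\Sigma$. By the hypotheses, its intersection with the support of $v$ is covered by the cubes $U^j$, and within $U^j$ it satisfies $|z-h(y_j)|\leq Ca$. Each $U^j$ satisfies the assumption of Step 1. Moreover, $|T|(U^j)\leq\ep^{-C}\rho^{d-1}$ by \eqref{eq:jac} and Lemma~\ref{lem:area}(i). So \eqref{eq:strain} gives
\[
\int S\cdot dT=\sum_jh(y_j)\,T(U^j)\cdot\mathsf S(y_j)+O\Big(\ep^{-C}r^{d-3}\big(a+A\rho/r+A^2/r\big)\Big).
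\]
By \eqref{eq:KB},
\[
T(U^j)\cdot\mathsf S(y_j)=\sigma\rho^{d-1}\Delta f(y_j)+O(\ep\rho^{d-1}/r^2).
\]
There is a point of $\Sigma$ above each $y_j$, so $h$ varies by at most $Ca$ on each square. Replacing the sum by an integral and using $\max(A,\rho)\leq\delta r$, we obtain
\[
\int S\cdot dT=r^{d-3}\Big(\sigma\int h\,(\Delta\varphi)_r+O\big(\ep A+\ep^{-C}a\big)\Big).
\]
Since $\sigma>0$, comparison with \eqref{eq:ward} proves the proposition for $C_*$ large. \qed

\begin{thebibliography}{99}
\small
\bibitem{AK} Y.~Aoun and K.~Khettabi. Non-perturbative finite connectivities in supercritical Bernoulli percolation on $\Z^d$ with $d\geq3$. arXiv:2610.08682.
\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).
\bibitem{vB} H.~van Beijeren. Interface sharpness in the Ising system. \emph{Comm. Math. Phys.} 40 (1975).
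\bibitem{BS} I.~Benjamini and O.~Schramm. Conformal invariance of Voronoi percolation. \emph{Comm. Math. Phys.} 197 (1998).
\bibitem{Bod} T.~Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207 (1999).
\bibitem{BLS} F.~Buff, R.~Lovett and F.~Stillinger. Interfacial density profile for fluids in the critical region. \emph{Phys. Rev. Lett.} 15 (1965).
\bibitem{CIV} M.~Campanino, D.~Ioffe and Y.~Velenik. Fluctuation theory of connectivities for subcritical random cluster models. \emph{Ann. Probab.} 36 (2008).
\bibitem{Cer} R.~Cerf. Large deviations for three dimensional supercritical percolation. \emph{Ast\'erisque} 267 (2000).
\bibitem{CMN} A.~Chiarini, S.~Muirhead and M.~Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.
\bibitem{DS} B.~Dembin and F.~Severo. Supercritical sharpness for Voronoi percolation. arXiv:2311.00555.
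\bibitem{DERST} S.~Diskin, P.~Easo, R.~R.~Radhakrishnan, B.~Sudakov and V.~Tassion. Supercritical sharpness of percolation. arXiv:2603.03257.
\bibitem{Dob} R.~Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17 (1972).
\bibitem{FH} A.~Fribergh and A.~Hammond. Mass gap for finite connections in supercritical percolation. arXiv:2611.31981.
\bibitem{GL} R.~Gheissari and E.~Lubetzky. Maximum and shape of interfaces in 3D Ising crystals. \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{GG} G.~Gielis and G.~Grimmett. Rigidity of the interface in percolation and random-cluster models. \emph{J. Stat. Phys.} 109 (2002).
\bibitem{GM} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
\bibitem{KB} J.~Kirkwood and F.~Buff. The statistical mechanical theory of surface tension. \emph{J. Chem. Phys.} 17 (1949).
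\bibitem{LP} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
\bibitem{Mag} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem{Ric} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.} 274 (2007).
\bibitem{Sav} O.~Savin. Phase transitions, minimal surfaces and a conjecture of De Giorgi. \emph{Current Developments in Mathematics} 2009.
\bibitem{Sim87} L.~Simon. A strict maximum principle for area minimizing hypersurfaces. \emph{J. Differential Geom.} 26 (1987).
\bibitem{Sim97} L.~Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{TZ} D.~Triezenberg and R.~Zwanzig. Fluctuation theory of surface tension. \emph{Phys. Rev. Lett.} 28 (1972).
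\bibitem{Won} R.~Wongkew. Volumes of tubular neighbourhoods of real algebraic varieties. \emph{Pacific J. Math.} 159 (1993).
\end{thebibliography}

\end{document}
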